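\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Global regularity for the critical SQG equation on manifolds and domains of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth solutions of the critical quasi-geostrophic equation
\[
\theta_t+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=J\nabla\Lambda^{-1}\theta,
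\]
are global on every closed Riemannian manifold of dimension $n\ge2$. The main step is a H\"older estimate in which the geometry enters only through the dimension, the diameter and a lower bound for the Ricci curvature. It holds for every incompressible velocity that is pointwise dominated by $|\nabla\Lambda^{-1}\theta|$. The proof uses neither translations nor moving frames. It also gives global existence and uniqueness of strong solutions in smooth bounded domains of $\R^n$, for every $n\geq 2$.
\end{abstract}

\section{Introduction}

Let $\Lambda=(-\Delta)^{1/2}$. In the drift-diffusion equation
\begin{equation}\label{e:dd}
\theta_t+u\cdot\nabla\theta+\Lambda\theta=0,\qquad \dv u=0,
\end{equation}
transport and dissipation have the same order. The dilation $(x,t)\mapsto(rx,rt)$ preserves the form of the equation and the size of $u$, so bounded drifts are critical. For such drifts, bounded solutions in $\R^n$ are H\"older continuous \cite{CV,S}. In the surface quasi-geostrophic (SQG) equation, $u$ is a Riesz transform of $\theta$. The maximum principle bounds $\theta$, but it allows the average of $u$ on a ball of radius $r$ to be as large as $\log(1/r)$.

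In flat space this logarithm is harmless, since a constant velocity can be removed by a change of frame. Caffarelli and Vasseur \cite{CV} proved global regularity by making such a change at each scale. The proofs of Kiselev, Nazarov and Volberg \cite{KNV}, Kiselev and Nazarov \cite{KN}, Constantin and Vicol \cite{CVi}, and Caselli \cite{Ca} also rely on translations.

Less is known when translations are not available. Alonso-Or\'an, C\'ordoba and Mart\'inez \cite{ACM1,ACM2} studied the problem on compact manifolds. They proved a logarithmic modulus of continuity and global regularity for SQG on the round two-sphere, where rotations can be used. Constantin and Ignatova \cite{CI} formulated the equation in bounded domains of any dimension and obtained interior estimates. In planar domains, Stokols and Vasseur \cite{StV} proved H\"older continuity up to the boundary, and Constantin, Ignatova and Nguyen \cite{CIN} proved global well-posedness. The reflection argument of \cite{CIN} uses the two-dimensional structure of the nonlinearity.

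In this paper we treat both settings in every dimension. Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $\cR=\nabla\Lambda^{-1}$, where $\Lambda^{-1}$ is taken to vanish on constants. Let $J$ be a smooth field of skew-adjoint endomorphisms of $TM$ such that $\dv(J\nabla f)=0$ for every $f$. This says that the associated two-form is co-closed. The rotation by a right angle on an oriented surface and the complex structure of a K\"ahler manifold are examples. The SQG equation is \eqref{e:dd} with
\begin{equation}\label{e:law}
u=J\cR\theta .
\end{equation}
After multiplying $\theta$ by a constant we may assume that $J$ has operator norm at most one. After a dilation we may assume that $M$ has diameter one.

\begin{thm}\label{t:main}
For every $\theta_0\in C^\infty(M)$, the system \eqref{e:dd}--\eqref{e:law} has a unique solution $\theta\in C^\infty(M\times[0,\infty))$ with $\theta(\cdot,0)=\theta_0$.
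\end{thm}

Theorem~\ref{t:main} follows from an a priori estimate that requires much less of the manifold and of the velocity.

\begin{thm}\label{t:holder}
Assume that $M$ has diameter one and $\operatorname{Ric}\ge-K$, with $K\geq0$. Let $\theta$ and $u$ be smooth, satisfy \eqref{e:dd} on $M\times[0,T]$, and obey
\begin{equation}\label{e:dom}
|u|\le|\cR\theta| .
\end{equation}
Put $L=\|\theta(\cdot,0)\|_{L^\infty}$ and $H(t)=e^{C(1+L)}\log(2+1/t)$. If $C=C(n,K)$ is large enough, then for $0<t\le T$ and $x,y\in M$,
\begin{equation}\label{e:holder}
\|u(\cdot,t)\|_{L^\infty}\le H(t),\qquad
|\theta(x,t)-\theta(y,t)|\le 6L\,d(x,y)^{1/H(t)} .
\end{equation}
\end{thm}

\begin{remark}
The estimate does not involve the sectional curvature, the injectivity radius, the volume or any derivative of $J$. It is uniform along families of manifolds that collapse or develop singularities under a fixed lower Ricci bound.
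\end{remark}

\begin{remark}
Condition \eqref{e:dom} only restricts the speed. Even on a flat torus it gives no control on the direction of $u$, so it does not provide the $BMO$ bound used in \cite{CV,KN}.
\end{remark}

The difficulty is that there is no parallel or Killing field to subtract from $u$. We therefore keep the whole velocity, and show that its growth through the scales is paid for by the decay of $\theta$. Let $\omega_j$ bound the oscillation of $\theta$ at the scale $4^{-j}$. At that scale $u$ is the sum of a part bounded by a number $A_j$ and a part controlled only in an integral norm. We prove that one may take
\[
\omega_{j+1}=\Big(1-\frac{\gamma}{A_j}\Big)\omega_j,\qquad A_{j+1}=A_j+C\omega_j .
\]
The quantity $\omega_j+(\gamma/C)\log A_j$ is then nonincreasing, and so $A_j$ stays bounded. It is essential that the gain be of order $1/A_j$, and not a higher power of $1/A_j$.

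To obtain this gain we use a barrier whose height is driven by a local average of the solution, an idea due to Silvestre \cite{S}. We carry out the comparison on local integrals, where incompressibility and integral bounds on the drift can be used, as in \cite{SV}. The gain itself comes from the interaction of positive and negative parts exploited in \cite{CCV}. The idea of estimating the velocity by the modulus under construction goes back to \cite{KNV}.

Section~\ref{s:prelim} collects the tools and reduces Theorem~\ref{t:main} to Theorem~\ref{t:holder}, which is proved in Section~\ref{s:osc}. Bounded domains are treated in Section~\ref{s:domain} (Theorem~\ref{t:domain}).

\section{Preliminaries}\label{s:prelim}

Let $M$ be as in Theorem~\ref{t:holder}. Unless stated otherwise, $c$, $C$ and $\nu$ are positive constants depending only on $n$ and $K$. For a ball $B$ we write $\|f\|_{q,B}=(|B|^{-1}\int_B|f|^q)^{1/q}$. The heat kernel is denoted by $h_s(x,y)$. We use the following classical facts.

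\begin{thm}[\bf Analysis under a lower Ricci bound]\label{t:facts}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For $0<r\le\rho\le1$ we have $c(\rho/r)^\nu\le|B_\rho(x)|/|B_r(x)|\le C(\rho/r)^n$. The upper bound also holds for $\rho>1$.
\item For $0<s\le1$ and $d=d(x,y)$,
\[
h_s(x,y)\ge\frac{c\,e^{-Cd^2/s}}{|B_{\sqrt s}(x)|},\qquad
h_s(x,y)+\sqrt s\,|\nabla_xh_s(x,y)|\le\frac{C\,e^{-cd^2/s}}{|B_{\sqrt s}(x)|}.
\]
For $s\ge1$ we have $\big|h_s-|M|^{-1}\big|+|\nabla_xh_s|\le Ce^{-cs}|M|^{-1}$.
\item For $x_0\in M$ and $r\le1$ there is a smooth $0\le\varphi\le1$, equal to one on $B_{r/4}(x_0)$ and supported in $B_{r/2}(x_0)$, with $r|\nabla\varphi|+r^2|\Delta\varphi|\le C$.
\item For $1<q<\infty$ we have $\|\cR f\|_{L^q}\le C(n,K,q)\|f\|_{L^q}$.
\end{enumerate}
\end{thm}

Part (i) is the Bishop--Gromov inequality, together with the reverse doubling that it implies on a connected manifold. Part (ii) follows from the Li--Yau estimates for the heat equation and for the first eigenvalue \cite{LY,D,SY}. Part (iii) is \cite[Theorem 6.33]{CC}. Part (iv) follows from Bakry's inequality \cite{B} and the boundedness of $\Lambda^{-1}$ on $L^q$, which is a consequence of (ii).

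Recall the formulas
\begin{equation}\label{e:sub}
\Lambda f=\frac1{2\sqrt\pi}\int_0^\infty(f-e^{s\Delta}f)\frac{\dd s}{s^{3/2}},\qquad
\cR f=\frac1{\sqrt\pi}\int_0^\infty\nabla e^{s\Delta}f\,\frac{\dd s}{s^{1/2}} .
\end{equation}
With $k=\frac1{2\sqrt\pi}\int_0^\infty h_s\,s^{-3/2}\dd s$, the quadratic form of $\Lambda$ is
\[
\cE(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))\,k(x,y)\dd x\dd y .
\]
Integrating (ii) in $s$ and using (i), we find $\kappa=\kappa(n,K)\in(0,1]$ such that, for $r\le1$ and $\rho>0$,
\begin{align}
&k(x,y)\ge\frac{\kappa}{r\,|B_{r/2}(x_0)|}\quad\text{for }x,y\in B_{r/2}(x_0),\label{e:klow}\\
&\int_{d(x,y)\ge\rho}k(x,y)\dd y\le\frac C\rho,\qquad
|\cR(x,y)|\le\frac{C}{|B_{d(x,y)}(x)|}.\label{e:kup}
\end{align}
Here $\cR(x,y)$ is the kernel of $\cR$ off the diagonal. The cutoff in (iii) satisfies $|\varphi-e^{s\Delta}\varphi|\le C\min(s/r^2,1)$, and hence
\begin{equation}\label{e:cut}
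|\Lambda\varphi|\le C/r .
\end{equation}

The next lemma is a maximum principle with an integrable source. Its proof combines Nash's inequality with De Giorgi's iteration.

\begin{lemma}[\bf An integral maximum principle]\label{l:max}
Let $B$ be a ball of radius $r\le1$, and let $0<t_2-t_1\le r$. Let $w\ge0$ be Lipschitz on $M\times[t_1,t_2]$, and vanish outside $B$ and at time $t_1$. Assume that for every $\lambda\ge0$ the function $w_\lambda=(w-\lambda)_+$ satisfies
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int w_\lambda^2+\cE(w_\lambda,w_\lambda)\le\int fw_\lambda .
\]
Then $w\le CrF$, where $F=\sup_t\|f(\cdot,t)\|_{2n,B}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:max}]
We may assume $F>0$. We divide the measure and the form $\cE$ by $|B|$. Let $g$ vanish outside $B$, and let $\rho\le r$. Since $1-e^{-z}\le\sqrt z$, the spectral theorem and Theorem~\ref{t:facts} give
\begin{equation}\label{e:nash}
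\|g\|_2^2=\langle g-e^{\rho^2\Delta}g,g\rangle+\langle e^{\rho^2\Delta}g,g\rangle
\le\rho\,\cE(g,g)+C_0(r/\rho)^n\|g\|_1^2 .
\end{equation}
Let $a=a(\lambda)\le1$ be the supremum in time of the measure of $\{w>\lambda\}$, and put $y(t)=\|w_\lambda\|_2$. Then $\|w_\lambda\|_1^2\le ay^2$ and $\int fw_\lambda\le Fa^{\frac12-\frac1{2n}}y$.

If $0<2C_0a\le1$, we take $\rho=r(2C_0a)^{1/n}$ in \eqref{e:nash} and obtain $y'\le-y/(2\rho)+Fa^{\frac12-\frac1{2n}}$. If $2C_0a>1$, we discard $\cE$ and integrate over a time at most $r$. In both cases $y\le CrFa^{\frac12+\frac1{2n}}$. By Chebyshev's inequality,
\[
(\lambda'-\lambda)^2a(\lambda')\le C(rF)^2a(\lambda)^{1+1/n}\qquad\text{for }\lambda'>\lambda .
\]
Thus $a_i=a\big(NrF(1-2^{-i})\big)$ satisfies $a_{i+1}\le CN^{-2}4^ia_i^{1+1/n}$. If $N=N(n,K)$ is large, induction gives $a_i\le4^{-ni}$. Hence $w\le NrF$.
\end{proof}

\begin{prop}\label{p:reduce}
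Theorem~\ref{t:holder} implies Theorem~\ref{t:main}.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:reduce}]
In this proof the constants may depend on $M$, $J$, $L$ and the number of derivatives. The operator $J\cR$ is pseudodifferential of order zero \cite{Se1}, so it is bounded on $W^{i,q}$ for $1<q<\infty$. Let $m>n+4$ be even. Since $\Delta$ commutes with $\Lambda$ and $\dv u=0$,
\begin{equation}\label{e:Hm}
\frac12\frac{\mathrm d}{\mathrm dt}\|\Lambda^m\theta\|_2^2+\|\Lambda^{m+\frac12}\theta\|_2^2
\le C\sum_{\substack{i,j\le m\\ i+j\le m+1}}\int|\nabla^iu|\,|\nabla^j\theta|\,|\Lambda^m\theta| .
\end{equation}
The right side is at most $C\|\theta\|_{H^m}^3$. The usual energy method gives a unique local smooth solution, which can be continued as long as its Sobolev norms stay bounded.

Fix a small $t_*>0$. For $t\ge t_*$, Theorem~\ref{t:holder} gives a fixed modulus of continuity. For every $\eps\in(0,1)$ we can therefore choose $\eta>0$, independent of time, such that $\|\theta-e^{\eta\Delta}\theta\|_\infty\le\eps$. Put $s=m+\frac12$, $q_i=2s/i$ and $Y=1+\|\theta\|_{H^s}$. We apply the Gagliardo--Nirenberg inequality $\|f\|_{W^{i,q_i}}\le C\|f\|_\infty^{1-i/s}\|f\|_{H^s}^{i/s}$ (see \cite{BM}) to $f=\theta-e^{\eta\Delta}\theta$. This gives
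\[
\|\theta\|_{W^{i,q_i}}\le C\eps^{1/(2s)}Y^{i/s}+C_\eps,\qquad 1\le i\le m .
\]
If $i+j=m+1$, then $1/q_i+1/q_j+1/q_m=1$. By H\"older's inequality, the right side of \eqref{e:Hm}, including its lower order terms, is at most $C\eps^{1/(2s)}Y^2+C_\eps Y^{2-1/s}$. For small $\eps$ the dissipation absorbs this up to a constant. Hence every $H^m$ norm stays bounded on finite time intervals.
\end{proof}

\section{Decay of the oscillation}\label{s:osc}

We first pass from one scale to the next. Fix $(x_0,t_0)$ and write $B_\rho=B_\rho(x_0)$. Let $\sigma\in(0,1)$ be a small constant, to be chosen in terms of $n$ and $K$. Until it is chosen, the constants $C$ do not depend on it. Given $r\le1$ and $A\ge1$, put
\[
\tau=\frac{\sigma r}{A},\qquad t_1=t_0-\tau,
\]
and assume $t_1\ge0$. Let $I=[a_-,a_+]$ be an interval of length $\omega>0$. We make three assumptions for all $t\in[t_1,t_0]$.
\begin{enumerate}
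\renewcommand{\labelenumi}{(H\arabic{enumi})}
\item $\theta(x,t)\in I$ for $x\in B_r$.
\item $\displaystyle\int_{M\setminus B_r}\dist(\theta(y,t),I)\,k(x,y)\dd y\le\frac{\sigma\omega}r$ for $x\in B_{r/2}$.
\item $\|(|u(\cdot,t)|-A)_+\|_{2n,B_r}\le\sigma$.
\end{enumerate}

\begin{prop}\label{p:osc}
If $\sigma=\sigma(n,K)$ is small enough and {\rm(H1)--(H3)} hold, then the oscillation of $\theta$ on $B_{r/4}\times[t_0-\tau/4,t_0]$ is at most $\big(1-\frac{\kappa\sigma}{2A}\big)\omega$.
\end{prop}

Let $\bar\theta(t)$ be the average of $\theta(\cdot,t)$ over $B_{r/2}$, and define
\[
m_\pm(t)=\frac\kappa r\int_{t_1}^t|a_\pm-\bar\theta(t')|\dd t',\qquad \mu=\frac{\kappa\sigma\omega}{A}.
\]
Both functions are nondecreasing. Since $\bar\theta\in I$,
\begin{equation}\label{e:sum}
m_+(t)+m_-(t)=\mu\,\frac{t-t_1}{\tau}\le\mu .
\end{equation}
We will show that on $B_{r/4}$ the upper bound for $\theta$ drops by almost $m_+$, and the lower bound rises by almost $m_-$.

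Let $\varphi$ be the cutoff from Theorem~\ref{t:facts}. Let $E=C_*\sigma\omega/r$, with $C_*$ to be fixed, and set
\[
v=\theta-a_++m_+\varphi-E\,(t-t_1),\qquad w=v_+\mathbf 1_{B_r}.
\]
By (H1), we have $v\le0$ on $B_r\setminus B_{r/2}$, and on all of $B_r$ at time $t_1$. So $w$ is Lipschitz, and vanishes outside $B_{r/2}$ and at time $t_1$. For $\lambda\ge0$ and $w_\lambda=(w-\lambda)_+$, equation \eqref{e:dd} gives
\begin{equation}\label{e:identity}
\frac12\frac{\mathrm d}{\mathrm dt}\int w_\lambda^2=\int(m_+'\varphi-E)\,w_\lambda+\cA+\cD,
\end{equation}
where $\cA=-\int w_\lambda\,u\cdot\nabla\theta$ and $\cD=-\cE(\theta,w_\lambda)$. The next two lemmas estimate these terms.

\begin{lemma}[\bf The transport term]\label{l:adv}
We have
\[
\cA\le\frac Cr\int\big(\sigma\omega+\mu\,(|u|-A)_+\big)\,w_\lambda .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:adv}]
Where $w_\lambda>0$ we have $\nabla\theta=\nabla w_\lambda-m_+\nabla\varphi$. Since $\dv u=0$, it follows that $\cA=m_+\int w_\lambda\,u\cdot\nabla\varphi$. It remains to use $m_+\le\mu$, $|u|\le A+(|u|-A)_+$ and $\mu A\le\sigma\omega$.
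\end{proof}

\begin{lemma}[\bf The diffusion term]\label{l:diss}
We have
\[
\cD\le-\cE(w_\lambda,w_\lambda)+\Big(\frac{C\sigma\omega}r-m_+'\Big)\int w_\lambda .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:diss}]
Put $g=v-\lambda-w_\lambda$. Then $gw_\lambda=0$, and $\theta$ differs from $w_\lambda+g-m_+\varphi$ by a function of time. Therefore
\begin{equation}\label{e:Dsplit}
\cD=-\cE(w_\lambda,w_\lambda)+\iint w_\lambda(x)g(y)k(x,y)\dd y\dd x+m_+\cE(\varphi,w_\lambda).
\end{equation}
By \eqref{e:cut}, the last term is at most $C\mu r^{-1}\int w_\lambda$.

Let $x\in B_{r/2}$. On $B_r$ we have $g=\min(v-\lambda,0)$, so $g\le0$ and $g\le\theta-a_++\mu$ there. By \eqref{e:klow},
\begin{equation}\label{e:gain}
\int_{B_r}g(y)k(x,y)\dd y\le\frac{\kappa}{r|B_{r/2}|}\int_{B_{r/2}}g
\le\frac\kappa r(\bar\theta-a_++\mu)=-m_+'+\frac{\kappa\mu}r .
\end{equation}
Outside $B_r$ we have $g\le\theta-a_+$, so by (H2) that region contributes at most $\sigma\omega/r$. The lemma follows, since $\mu\le\sigma\omega$.
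\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:osc}]
We insert both lemmas in \eqref{e:identity} and note that $m_+'(\varphi-1)\le0$. We fix $C_*$ so large that $E$ absorbs the terms $C\sigma\omega/r$. Then $w$ satisfies the hypothesis of Lemma~\ref{l:max} with $f=C\mu r^{-1}(|u|-A)_+$, and (H3) gives $w\le C\sigma\mu$. Also $E\tau=C_*\sigma\mu/\kappa$. The same argument applies to $-\theta$, so on $B_{r/4}\times[t_1,t_0]$ we have
\[
a_-+m_-(t)-C\sigma\mu\le\theta\le a_+-m_+(t)+C\sigma\mu .
\]
For $t\ge t_0-\tau/4$ we may replace $m_\pm(t)$ by $m_\pm(t_0-\tau/4)$. By \eqref{e:sum}, the oscillation is at most $\omega-\frac34\mu+2C\sigma\mu$. This is at most $\omega-\mu/2$ for small $\sigma$.
\end{proof}

From now on $\sigma$ is fixed. The last lemma determines how large $A$ has to be.

\begin{lemma}[\bf The velocity]\label{l:vel}
There is $C_1=C_1(n,K)$ with the following property. If $\theta$ is continuous, $|\theta|\le L$ and $r\le1$, then on $B_r$
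\[
|\cR\theta|\le G+C_1\sum_{i\ge1,\ 4^ir\le4}\osc_{B_{4^ir}}\theta,
\]
for a function $G\ge0$ with $\|G\|_{4n,B_r}\le C_1L$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:vel}]
Put $f=\theta-\theta(x_0)$, so that $\cR\theta=\cR f$, and let $G=|\cR(f\mathbf 1_{B_{4r}})|$. The bound on $G$ follows from parts (i) and (iv) of Theorem~\ref{t:facts}. Let $x\in B_r$ and $\rho=4^ir$ with $i\ge2$. By \eqref{e:kup} and doubling, $|\cR(x,y)|\le C/|B_\rho|$ for $y\in B_\rho\setminus B_{\rho/4}$. This annulus therefore contributes at most $C\osc_{B_\rho}\theta$, and it is empty if $\rho>4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:holder}]
We may assume $L>0$. By the maximum principle, $|\theta|\le L$. Fix $x_0\in M$ and $t_0\in(0,T]$, and put
\[
r_0=\min(1,t_0),\qquad r_j=4^{-j}r_0,\qquad N=1+\log_4(1/r_0).
\]
For a small constant $\gamma\le\kappa\sigma/2$, define
\begin{equation}\label{e:rec}
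\begin{aligned}
\omega_0&=2L, & \omega_{j+1}&=(1-\gamma/A_j)\,\omega_j,\\
A_0&=1+2C_1LN+C_1^2L^2/\sigma,\qquad & A_{j+1}&=A_j+C_1\omega_j .
\end{aligned}
\end{equation}
Let $\tau_j=\sigma r_j/A_j$ and $Q_j=B_{r_j}\times[t_0-\tau_j,t_0]$. Note that $\tau_0\le t_0$ and $\tau_{j+1}\le\tau_j/4$.

We claim that there are nested intervals $I_j$ of length $\omega_j$ with $\theta(Q_j)\subset I_j$. We start with $I_0=[-L,L]$, which contains all values of $\theta$. Suppose that $I_0,\dots,I_j$ have been found. We check the hypotheses of Proposition~\ref{p:osc} for $(r,A,I)=(r_j,A_j,I_j)$. Condition (H1) is the induction hypothesis.

For (H2), let $i<j$. On $B_{r_i}\setminus B_{r_{i+1}}$, and on all of $M\setminus B_{r_1}$ when $i=0$, we have $\dist(\theta,I_j)\le\omega_i-\omega_j$. These sets are at distance at least $r_{i+1}/2$ from $B_{r_j/2}$. By \eqref{e:kup}, the integral in (H2) is at most
\begin{equation}\label{e:tail}
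C\sum_{i<j}\frac{\omega_i-\omega_j}{r_{i+1}}
\le\frac{C\omega_j}{r_j}\sum_{l\ge1}4^{-l}\big((1-\gamma)^{-l}-1\big)\le\frac{C\gamma\,\omega_j}{r_j}.
\end{equation}
We fix $\gamma=\gamma(n,K)$ so that $C\gamma\le\sigma$.

For (H3), we apply Lemma~\ref{l:vel} at each time. At most $N$ of the radii in the sum exceed $r_0$. By \eqref{e:dom}, in $Q_j$ we have
\begin{equation}\label{e:ubound}
|u|\le G+2C_1LN+C_1\sum_{i<j}\omega_i\le G+A_j-C_1^2L^2/\sigma .
\end{equation}
Since $(G-b)_+\le G^2/b$ for $b>0$, we get $(|u|-A_j)_+\le\sigma G^2/(C_1L)^2$. This proves (H3).

Proposition~\ref{p:osc} now gives $\osc_{Q_{j+1}}\theta\le\omega_{j+1}$, so we can choose $I_{j+1}\subset I_j$. The claim follows.

It remains to solve the recursion. By \eqref{e:rec},
\[
\log A_{j+1}-\log A_j\le\frac{C_1\omega_j}{A_j}=\frac{C_1}{\gamma}(\omega_j-\omega_{j+1}).
\]
The right side telescopes, and hence
\[
A_j\le A_\infty:=A_0\,e^{2C_1L/\gamma}\qquad\text{for all }j.
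\]
If the constant in $H=H(t_0)$ is large enough, then $H$ exceeds $2A_\infty/\gamma$, $A_\infty+C_1L$ and $\log(4/r_0)$. Averaging \eqref{e:ubound} over $B_{r_j}$ and letting $j\to\infty$ gives $|u(x_0,t_0)|\le H$. Moreover $\omega_j\le2L\,4^{-j/H}$. Therefore, for every $x$,
\[
|\theta(x,t_0)-\theta(x_0,t_0)|\le2L\Big(\frac{4\,d(x,x_0)}{r_0}\Big)^{1/H}\le2eL\,d(x,x_0)^{1/H}.\qedhere
\]
\end{proof}

\section{The case of a bounded domain}\label{s:domain}

Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain of diameter one. Now $\Delta$ is the Dirichlet Laplacian and $J$ is a constant skew-symmetric matrix of norm at most one, as in \cite{CI}. The field \eqref{e:law} is divergence-free and tangent to $\partial\Omega$. Constants may depend on $\Omega$.

Fix $p>n+1$. Let $X_T$ be the space of functions in $W^{1,p}(\Omega\times(0,T))$ that vanish on $\partial\Omega\times(0,T)$. Its elements are H\"older continuous. Let $X$ be the space of their traces at $t=0$; it contains $W^{1,p}_0(\Omega)$.

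\begin{thm}\label{t:domain}
For every $\theta_0\in X$, the system \eqref{e:dd}--\eqref{e:law} has a unique solution with initial value $\theta_0$ that belongs to $X_T$ for all $T>0$. It satisfies \eqref{e:holder} on $\overline\Omega$, with $C=C(\Omega)$.
\end{thm}

\begin{remark}
If $\theta_0$ is Lipschitz and vanishes on $\partial\Omega$, the theorem applies for every $p$. The solution is then $C^\beta$ up to the boundary for every $\beta<1$. We do not prove higher regularity at the boundary. For $n=2$, see \cite{CIN}.
\end{remark}

Put $\delta(x)=\dist(x,\partial\Omega)$. The Dirichlet heat kernel lies below the Euclidean one and satisfies the standard bounds (see \cite{D,Z,CI})
\begin{equation}\label{e:dirheat}
\begin{gathered}
h_s(x,y)\le C\,\frac{\delta(x)}{\sqrt s}\,\frac{e^{-c|x-y|^2/s}}{s^{n/2}},\qquad
|\nabla_xh_s(x,y)|\le C\,\frac{e^{-c|x-y|^2/s-cs}}{s^{(n+1)/2}},\\
1-e^{s\Delta}1(x)\le Ce^{-c\delta(x)^2/s}.
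\end{gathered}
\end{equation}
We also use the following facts, valid for $1<q<\infty$ (see \cite{Se2,CDMY,KW}). The domain of $\Lambda$ in $L^q$ is $W_0^{1,q}$, so $\cR$ is bounded on $L^q$. The operator $\Lambda$ has maximal $L^q$ regularity. The operator $\cL=-\Delta$ has bounded imaginary powers, and for $\psi(z)=z^{1/4}/(1+z)$,
\begin{equation}\label{e:square}
\Big\|\Big(\int_0^\infty|\psi(\cL/s)f|^2\frac{\dd s}s\Big)^{1/2}\Big\|_{L^q}\le C_q\|f\|_{L^q}.
\end{equation}

Constants no longer lie in the kernel of $\cR$, and we replace them by cutoffs. For $x_0\in\Omega$ and $\delta_0=\delta(x_0)$, let $\chi$ be a standard cutoff, equal to one on $B_{\delta_0/2}(x_0)$ and supported in $B_{3\delta_0/4}(x_0)$. From \eqref{e:dirheat} and $e^{s\Delta}\chi=\chi+\int_0^se^{s'\Delta}\Delta\chi\dd s'$ we get
\begin{equation}\label{e:chi}
\|\nabla e^{s\Delta}\chi\|_\infty\le C\min\big(\delta_0^{-1},\,\delta_0^ns^{-(n+1)/2}\big),\qquad\text{and so}\qquad\|\cR\chi\|_\infty\le C .
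\end{equation}

\begin{lemma}[\bf The estimate up to the boundary]\label{l:bdry}
Every solution $\theta\in X_T$ of \eqref{e:dd}--\eqref{e:law} satisfies \eqref{e:holder}.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:bdry}]
We extend $\theta$ and $u$ by zero and repeat Section~\ref{s:osc} with Euclidean balls centered at $x_0\in\Omega$. The computations there need only $W^{1,p}$ regularity. The form of $\Lambda$ is now
\[
\cE(f,g)=\cE_0(f,g)+\int_\Omega Pfg,\qquad P=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{s\Delta}1)\frac{\dd s}{s^{3/2}},
\]
where $\cE_0$ is the double integral over $\Omega\times\Omega$. By \eqref{e:dirheat}, we have $c/\delta\le P\le C/\delta$, and \eqref{e:kup} holds. Lemmas~\ref{l:max} and~\ref{l:adv} are unchanged, provided $w$ vanishes on $\partial\Omega$. Four points need attention.

\emph{The cutoff.} We claim that $|\cE_0(\varphi,w_\lambda)|\le Cr^{-1}\int w_\lambda$. Let $b_s(x)=\int(\varphi(x)-\varphi(y))h_s(x,y)\dd y$ and $\delta=\delta(x)$. For $s\ge\delta^2$, the first bound in \eqref{e:dirheat} gives $|b_s|\le C\delta/r$. For $s\le\delta^2$, we compare $h_s$ with the Euclidean kernel. Their difference has one sign and mass at most $Ce^{-c\delta^2/s}$, so by Cauchy--Schwarz
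\[
|b_s|\le C\min(s/r^2,1)+Cr^{-1}\sqrt s\,e^{-c\delta^2/s}.
\]
Hence $\int_0^\infty|b_s|s^{-3/2}\dd s\le C/r$, which proves the claim.

Identity \eqref{e:Dsplit} holds for the part of $\cD$ that comes from $\cE_0$. Where $w_\lambda>0$ we have $\theta\ge w_\lambda+a_+-m_+$, so the remaining part satisfies
\begin{equation}\label{e:kill}
-\int P\theta w_\lambda\le-\int Pw_\lambda^2-(a_+-m_+)\int Pw_\lambda .
\end{equation}
The first term on the right completes $\cE_0(w_\lambda,w_\lambda)$ to $\cE(w_\lambda,w_\lambda)$.

\emph{Balls that meet the boundary.} If $B_r\not\subset\Omega$, then $0\in I$, and we define $\bar\theta=0$. Then $0\le m_+\le a_+$, so $w$ vanishes on $\partial\Omega$. After decreasing $\kappa$, we have $P\ge\kappa/r$ on $B_{r/2}\cap\Omega$. The last term in \eqref{e:kill} is thus at most $(-m_+'+\kappa\mu/r)\int w_\lambda$. We use this in place of \eqref{e:gain}, whose left side is still nonpositive. Lemma~\ref{l:diss} follows.

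\emph{Interior balls.} If $B_r\subset\Omega$, then \eqref{e:klow} holds by comparison with the Dirichlet heat kernel of $B_r$, and so does \eqref{e:gain}. On $B_{r/2}$ we have $P\le C/\delta_0\le C/r$. The last term in \eqref{e:kill} is therefore at most
\[
C\Big(\frac\mu r+\frac{\dist(0,I)}{\delta_0}\Big)\int w_\lambda .
\]
So Lemma~\ref{l:diss} holds if we add to (H2) the condition $\dist(0,I)/\delta_0\le\sigma\omega/r$. To check this in the induction, suppose $0\notin I_j$, and let $i<j$ be the last index with $0\in I_i$. Then $B_{r_{i+1}}\subset\Omega$. Hence $\dist(0,I_j)/\delta_0\le(\omega_i-\omega_j)/r_{i+1}$, which is one of the terms in \eqref{e:tail}.

\emph{The velocity.} In Lemma~\ref{l:vel} we take $f=\theta-\theta(x_0)\chi$. By \eqref{e:chi}, $|\cR\theta-\cR f|\le CL$. We have $|f|\le2\osc_{B_{4\rho}}\theta$ on $B_\rho$ for every $\rho$: this is clear if $\rho\le\delta_0/2$, and otherwise $\theta$ vanishes somewhere in $B_{4\rho}$. The proof then gives the same sum with one more term, of size at most $CL$. Both errors can be included in $G$.

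The rest of the proof of Theorem~\ref{t:holder} is unchanged.
\end{proof}

\begin{lemma}[\bf The linear equation]\label{l:linear}
There is $\eps_0=\eps_0(\Omega,p)>0$ with the following property. Let $V\in L^\infty(0,T;C^3(\overline\Omega))$ be divergence-free and tangent to $\partial\Omega$, and assume $\|u-V\|_{L^\infty}\le\eps_0$. For $f\in L^p(\Omega\times(0,T))$ and $v_0\in X$, the problem
\[
v_t+u\cdot\nabla v+\Lambda v=f,\qquad v(0)=v_0,
\]
has a unique solution in $X_T$. It satisfies $\|v\|_{X_T}\le C(\|f\|_{L^p}+\|v_0\|_X)$, where $C$ depends only on $\Omega$, $p$, $T$ and the norm of $V$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
It suffices to work on a short time interval whose length depends only on $\Omega$, $p$ and the norm of $V$. The flow $\Phi_t$ of $V$ preserves $\Omega$ and its measure. Put $U_tg=g\circ\Phi_t$ and $\cL_t=U_t\cL U_t^{-1}$. Then $\cL_t=-\dv(a_t\nabla)$ with $\|a_t-\mathrm{Id}\|_{C^1}\le Ct$. We claim that
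\begin{equation}\label{e:root}
\|(\cL_t^{1/2}-\Lambda)g\|_{L^p}\le Ct\,\|\Lambda g\|_{L^p}.
\end{equation}
Let $D=\cL_t-\cL$. By elliptic regularity, $D\cL^{-1}$ has norm at most $Ct$ on $L^p$. So does $\cL_t^{-1/2}D\cL^{-1/2}$, by the boundedness of the Riesz transforms on $L^p$ and $L^{p'}$. Complex interpolation gives the same bound for $S=\cL_t^{-1/4}D\cL^{-3/4}$. The resolvent formula for the square root yields, for $g$ in the domain of $\cL$,
\[
(\cL_t^{1/2}-\Lambda)g=\frac1\pi\int_0^\infty s^{1/2}(\cL_t+s)^{-1}D(\cL+s)^{-1}g\dd s
=\frac1\pi\int_0^\infty\psi(\cL_t/s)\,S\,\psi(\cL/s)\Lambda g\,\frac{\dd s}s .
\]
We pair this with a function in $L^{p'}$ and apply Cauchy--Schwarz in $\mathrm ds/s$. By the Marcinkiewicz--Zygmund theorem, $S$ has the same norm on $L^p(\Omega;L^2(\mathrm ds/s))$. Estimate \eqref{e:square} holds for $\cL_t$ by conjugation, and \eqref{e:root} follows.

The function $\tilde v=U_tv$ has to solve
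\[
\tilde v_t+\Lambda\tilde v=(\Lambda-\cL_t^{1/2})\tilde v-U_t\big((u-V)\cdot\nabla U_t^{-1}\tilde v\big)+U_tf .
\]
If $\eps_0$ and the time interval are small, the first two terms on the right define an operator of small norm from $X_T$ to $L^p$. Maximal regularity for $\Lambda$ and a Neumann series complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:domain}]
Let $g\in C^\alpha(\overline\Omega)$, $0<\alpha<1$, vanish on $\partial\Omega$. With $\chi$ as above, $|g(y)-g(x_0)\chi(y)|\le C[g]_{C^\alpha}|y-x_0|^\alpha$ and $|g(x_0)|\le[g]_{C^\alpha}\delta_0^\alpha$. By \eqref{e:dirheat} and \eqref{e:chi}, it follows that $\|\nabla e^{s\Delta}g\|_\infty\le Cs^{(\alpha-1)/2}[g]_{C^\alpha}$. Set
\[
V_\eta[g]=\frac1{\sqrt\pi}J\nabla\int_\eta^\infty e^{s\Delta}g\,\frac{\dd s}{s^{1/2}} .
\]
This field is divergence-free and tangent to $\partial\Omega$, and
\begin{equation}\label{e:approx}
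\|V_\eta[g]\|_{C^3}\le C_\eta\|g\|_\infty,\qquad\|J\cR g-V_\eta[g]\|_\infty\le C_\alpha\eta^{\alpha/2}[g]_{C^\alpha}.
\end{equation}
In particular, Lemma~\ref{l:linear} applies to the drift $u_0=J\cR\theta_0$. Let $\theta^*$ be the solution with this drift, with data $\theta_0$ and $f=0$. Then $\theta=\theta^*+z$ solves the nonlinear problem exactly when
\[
z_t+u_0\cdot\nabla z+\Lambda z=\big(u_0-J\cR(\theta^*+z)\big)\cdot\nabla(\theta^*+z),\qquad z(0)=0 .
\]
By Morrey's embedding and \eqref{e:approx}, we have $\|J\cR z\|_{L^\infty}\le C\|z\|_{X_T}$ uniformly for $T\le1$. Also $\|u_0-J\cR\theta^*\|_{L^\infty}$ and $\|\nabla\theta^*\|_{L^p}$ tend to zero with $T$. The contraction principle gives a local solution. It is unique, because every solution lies in the ball of contraction for small $T$.

Suppose that the maximal time of existence $T_*$ is finite. By Lemma~\ref{l:bdry}, $\theta$ is bounded in some $C^\alpha(\overline\Omega)$ on $[T_*/2,T_*)$. By \eqref{e:approx}, the velocity satisfies the hypothesis of Lemma~\ref{l:linear} on that whole interval, with $V=V_\eta[\theta]$ and one fixed $\eta$. Hence $\theta\in X_{T_*}$. It has a trace in $X$ at time $T_*$ and can be continued, which is a contradiction.
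\end{proof}

\end{document}
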